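\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\AT}{\mathrm{A}\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}

\title[Topological full groups and circle algebras]{$C^*$-algebras of topological full groups as inductive limits of circle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

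\begin{document}

\begin{abstract}
Let $(X,T)$ be a Cantor minimal system. We show that the full group $C^*$-algebra $C^*([[T]]')$ is an inductive limit of circle algebras, of real rank zero. Hence it has stable rank one and decomposition rank one, and it is classified by ordered $K$-theory.

The same holds for every group between $[[T]]'$ and $[[T]]$ on which the index map vanishes. For all other intermediate groups, the stable rank is two.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the structure of the group $C^*$-algebras of topological full groups. Let $T$ be a minimal homeomorphism of the Cantor set $X$, and let $[[T]]$ be the group of homeomorphisms which are locally powers of $T$. Our model is Putnam's theorem \cite{Pu} that $C(X)\rtimes\Z$ is an $\AT$-algebra, that is, an inductive limit of circle algebras.

Let $\pi$ be the Koopman representation of $[[T]]$ given by an invariant probability measure. Scarparo \cite{Sc} proved that $C^*_\pi([[T]]')=C^*_\pi([[T]])$, and that this algebra is the unitization of a hereditary subalgebra of $C(X)\rtimes\Z$. He deduced that this quotient of $C^*([[T]]')$ has real rank zero, and that $C^*([[T]]')$ is not AF. Brix and Scarparo \cite{BS} studied the corresponding representation for ample groupoids.

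The full algebra is nuclear, because $[[T]]$ is amenable \cite{JM}, and it is quasidiagonal \cite{CDE}. Its traces were classified by Dudko and Medynets \cite{DM}. Kerr and Petrakos \cite{KP} obtained stable rank one for the reduced $C^*$-algebras of certain $C^*$-simple topological full groups, by a method which, as they explain, needs non-amenability.

In Section \ref{main}, we show that $C^*([[T]]')$ itself is an $\AT$-algebra of real rank zero (Theorem \ref{thm}). Thus \emph{every} unitary representation of $[[T]]'$ generates such an algebra. It follows that $C^*([[T]]')$ has stable rank one and is classified by $K$-theory. Its decomposition rank is one, the least value allowed by Scarparo's theorem. We also determine exactly which groups between $[[T]]'$ and $[[T]]$ have an $\AT$ group algebra (Corollary \ref{sharp}).

The proof has two parts. In Sections \ref{circle} and \ref{wreath}, we show that certain homomorphisms between $C^*$-algebras of virtually abelian groups approximately take values in circle algebras, after being twisted by a bounded number of finite-dimensional unitaries. In Section \ref{berg}, we show that such twists are approximately inner. This replaces Berg's technique in Putnam's proof. Besides amenability, the main external inputs are the classification of simple nuclear $C^*$-algebras and a $K$-theory computation of Solleveld. Wreath products built from towers also play a central role in \cite{KT,KP}.

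Section \ref{examples} contains consequences for odometers and subshifts.

\section{Approximation by circle algebras}\label{circle}

Throughout, $D$ is a finite-dimensional $C^*$-algebra. A map $\varphi$ on a $C^*$-algebra $B$ is applied to $D\otimes B$ as $\mathrm{id}\otimes\varphi$, and $b\in B$ is identified with $1\otimes b$. Representations are unital.

A \emph{circle algebra} is an algebra of the form $C(\T)\otimes D$. We use the following standard facts (see \cite{El}, \cite{Lo} and \cite[Section 3.2]{Ro1}). Circle algebras are semiprojective. A separable $C^*$-algebra is $\AT$ if and only if each finite subset can be approximated arbitrarily well inside a subalgebra which is a quotient of a circle algebra. The class of $\AT$-algebras of real rank zero is closed under quotients, corners, matrix algebras and finite direct sums.

\begin{definition}
For self-adjoint $a\in D\otimes B$, let $\Delta_B(a)$ be the infimum of $\|a-b\|$ over all self-adjoint $b$ with finite spectrum such that $b\in D\otimes C$ for some subalgebra $C\subset B$ which is a quotient of a circle algebra.
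\end{definition}

The function $\Delta$ is $1$-Lipschitz and does not increase under $*$-homomorphisms. If $B_1,B_2\subset B$ are orthogonal subalgebras and $a_i\in D\otimes B_i$, then $\Delta_B(a_1+a_2)\le\max_i\Delta_{B_i}(a_i)$. By the facts above and functional calculus, a separable algebra $B$ is $\AT$ of real rank zero if and only if $\Delta_B$ vanishes for every $D$.

\begin{lemma}\label{seq}
Let $\cQ=\prod B_k/\bigoplus B_k$, and let $a\in D\otimes\cQ$ be represented by self-adjoint elements $a_k$. Then $\limsup\Delta_{B_k}(a_k)\le\Delta_\cQ(a)$.
\end{lemma}
\begin{proof}
A homomorphism $\varphi$ from a circle algebra $C$ to $\cQ$ lifts to homomorphisms $\varphi_k\colon C\to B_k$. Suppose $b\in D\otimes C$ is self-adjoint and $\varphi(b)$ has finite spectrum. Then the spectrum of $\varphi_k(b)$ eventually lies in any given neighbourhood of $\mathrm{sp}(\varphi(b))\cup\{0\}$. Functional calculus gives $\Delta_{B_k}(\varphi_k(b))\to0$.
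\end{proof}

For a finite set $\Omega$, let $\Gamma_\Omega:=\Z^\Omega\rtimes S_\Omega$, and let $(t_\omega)_{\omega\in\Omega}$ be the basis of $\Z^\Omega$. The \emph{degree} of $(n,s)\in\Gamma_\Omega$ is $\sum_\omega n(\omega)$. Let $\Lambda_\Omega=\Z_0^\Omega\rtimes S_\Omega$ be the subgroup of elements of degree zero. We identify $h\in\mathbb N$ with $\{0,\dots,h-1\}$.

The group $\Gamma_h$ is the extended affine Weyl group of $GL_h$, and $\Lambda_h$ is the affine Weyl group of type $\tilde A_{h-1}$. Solleveld \cite[Section 3]{So} proved that the $K$-groups of $C^*(\Gamma_h)$ and of $C^*(\Lambda_h)$ are free abelian.

\begin{lemma}\label{simple}
Let $G$ be $\Gamma_h$ or $\Lambda_h$, and let $B$ be a unital inductive limit of algebras $M_{n_k}(C^*(G))$, with $n_k\to\infty$. If $B$ is simple and has a unique tracial state, then $B$ is $\AT$ of real rank zero, and the trace determines strict comparison of its projections.
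\end{lemma}
\begin{proof}
The algebra $B$ satisfies the UCT and has finite decomposition rank \cite{EGM,KW}, so it is $\mathcal Z$-stable \cite{Wi}. It has non-zero projections of arbitrarily small trace. By \cite{Ro2}, it has strict comparison, stable rank one and real rank zero. Hence $K_0(B)$ is a simple, non-cyclic, weakly unperforated Riesz group. Both $K$-groups are torsion-free, so $K_0(B)$ is a dimension group.

By \cite{El}, some simple unital $\AT$-algebra of real rank zero has the same Elliott invariant as $B$. This invariant classifies simple, separable, unital, infinite-dimensional UCT algebras of finite nuclear dimension \cite[Corollary D]{TWW}.
\end{proof}

For the rest of this section, fix $h\geq2$, put $A:=C^*(\Lambda_h)$, and fix a self-adjoint $a\in D\otimes A$. The next lemma uses the construction of \cite{Go,Da}.

\begin{lemma}\label{goodearl}
Given $\epsilon>0$, there is a representation $\sigma\colon A\to M_k$ such that $\Delta_{M_{1+k}(A)}(a\oplus\sigma(a))<\epsilon$.
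\end{lemma}
\begin{proof}
Take finite-dimensional representations $\sigma_1,\sigma_2,\dots$ of $A$ such that every tail of the sequence is separating. Starting with $n_1=1$, form the limit $B$ of the unital maps
\[
M_{n_j}(A)\to M_{n_{j+1}}(A),\qquad x\mapsto x\oplus\sigma_j(x).
\]
After $m$ steps, $x$ becomes the direct sum of $x$ and a scalar matrix, and $x$ occupies a proportion at most $2^{-m}$ of the diagonal. If $x\neq0$, the scalar matrix is eventually non-zero. Hence $B$ is simple and has a unique tracial state. Now apply Lemmas \ref{simple} and \ref{seq}, using the canonical map $B\to\prod M_{n_j}(A)/\bigoplus M_{n_j}(A)$.
\end{proof}

Given a projection $p$ in a unital $C^*$-algebra $R$, let $R[k]$ be the corner of $M_{1+k}(R)$ with unit $1\oplus(1_k\otimes p)$.

\begin{lemma}\label{absorb}
Let $B$ be a unital $C^*$-algebra, $p\in B$ a projection and $I$ the ideal generated by $p$. Let $C$ be a unital $\AT$-algebra of real rank zero. Let $\alpha\colon\Lambda_h\to U(B)$ and $\psi\colon\Lambda_h\to U(C)$ be homomorphisms, with $\alpha(\Z_0^h)\subset1+I$. Put $R:=B\otimes C$, and define $\Theta\colon A\to R$ by $\Theta(g):=\alpha(g)\otimes\psi(g)$.

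Given $\epsilon>0$, there is a representation $\sigma\colon A\to M_k$ such that
\[
\Delta_{R[k]}\big(\Theta(a)\oplus(\sigma(a)\otimes p)\big)<\epsilon.
\]
\end{lemma}
\begin{proof}
Let $F$ run through an increasing sequence of finite sets exhausting $\Lambda_h$. The objects below depend on $F$, and $\approx$ means that, for each fixed $g\in\Lambda_h$, the error tends to zero along this sequence.

Let $\alpha_0(n,s):=\alpha(0,s)$, so that $c_g:=\alpha(g)-\alpha_0(g)\in I$. The ideal $I$ has an approximate unit of contractions of the form $\sum_jx_j^*px_j$. Given one, let $x\in M_{l,1}(B)$ be the column with entries $(h!)^{-1/2}px_j\alpha(s)$, indexed by $j$ and $s\in S_h$. Then $\|x\|\le1$ and $x\alpha_0(g)=\rho(g)x$, where $\rho$ is a multiple of the right regular representation of the quotient $S_h$. We choose $x$ so that $x^*xc_g\approx c_g$. Put
\[
V:=\begin{pmatrix}x^*\\(1_l\otimes p-xx^*)^{1/2}\end{pmatrix},\qquad
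\alpha':=\alpha\oplus(\rho\otimes p),\qquad\alpha_0':=\alpha_0\oplus(\rho\otimes p).
\]
Then $V^*V=1_l\otimes p$. The projection $P:=VV^*\in B[l]$ commutes with $\alpha_0'$ and has upper left entry $x^*x$. Therefore,
\begin{equation}\label{cut}
\alpha'(g)(1-P)\approx\alpha_0'(g)(1-P).
\end{equation}

Next, take F{\o}lner sets $\Sigma\subset\Lambda_h$ and finite quotients of $\Lambda_h$ into which they inject. Let $\lambda$ be the regular representation of such a quotient. Put $\chi(g):=\rho(g)\otimes p\otimes\psi(g)$ and
\[
W:=|\Sigma|^{-1/2}\sum_{f\in\Sigma}\delta_f\otimes\chi(f)^*.
\]
Let $\sigma_1:=\lambda\otimes1_l$, and let $m$ be its dimension. Then $W^*W=1_l\otimes p$ and $\sigma_1(g)W\approx W\chi(g)$.

Put $W':=1\oplus W$ and $\Theta_1:=\Theta\oplus(\sigma_1\otimes p)\colon A\to R[m]$. Consider the homomorphism
\[
\Theta_0(g):=W'\big(\alpha_0'(g)(1-P)\otimes\psi(g)\big)W'^*,
\]
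and let $P_0:=\Theta_0(1)$. Since $\alpha_0'$ factors through $S_h$, the range of $\Theta_0$ lies in a subalgebra of $P_0R[m]P_0$ which is $\AT$ of real rank zero. By \eqref{cut}, $\Theta_1(g)P_0\approx\Theta_0(g)$. Hence, with $P_1:=1-P_0$ and $\Xi:=P_1\Theta_1(\cdot)P_1$, we have $\Theta_1(g)\approx\Theta_0(g)+\Xi(g)$, and the maps $\Xi$ are asymptotically multiplicative. Moreover,
\[
P_1=W'PW'^*+\big(0\oplus(1_m\otimes p-WW^*)\big)\sim1_m\otimes p.
\]

Take $\sigma_0\colon A\to M_{k_0}$ from Lemma \ref{goodearl} for $\epsilon/2$. By Lemma \ref{seq}, eventually
\[
\Delta_{M_{1+k_0}(P_1R[m]P_1)}\big(\Xi(a)\oplus(\sigma_0(a)\otimes P_1)\big)<\epsilon/2.
\]
Use $P_1\sim1_m\otimes p$ in the last $k_0$ entries. This identifies the matrix algebra above with the corner of $R[m+k_0m]$ complementary to $P_0$. So $\sigma:=\sigma_1\oplus(\sigma_0\otimes1_m)$ eventually has the required property.
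\end{proof}

We also need a form of excision of pure states \cite{AAP}.

\begin{lemma}\label{excise}
Let $\cS$ be a simple $C^*$-algebra of real rank zero which contains $A$ unitally, and let $\sigma\colon A\to M_k$ be a representation. There are non-zero projections $f_n\in\cS$ and rows $V_n\in M_{1,k}(\cS)$ such that $V_n^*V_n=1_k\otimes f_n$ and $\|xV_n-V_n\sigma(x)\|\to0$ for all $x\in A$.
\end{lemma}
\begin{proof}
Write $A/\ker\sigma=\bigoplus_jM_{k_j}$, and let $m_j$ be the multiplicity of the $j$-th summand in $\sigma$. Lift the matrix units $e^j_{i1}$ to $x_i^j\in A$, with $0\le x_1^j\le1$. Let $b$ be strictly positive in $\ker\sigma$.

The positive element $b+1-x_1^j$ is not invertible. By real rank zero, its compression by some non-zero projection $f_n^j\in\cS$ has norm less than $1/n$. Since $\cS$ is simple, infinite-dimensional and of real rank zero, there is a projection $f_n\ne0$ such that each $f_n^j$ dominates $m_j$ orthogonal copies of $f_n$. Let $v^j_{l}$, for $1\le l\le m_j$, be partial isometries from $f_n$ onto these copies.

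As $n\to\infty$, we have $x_1^jv_l^j-v_l^j\to0$, and $xv_l^j\to0$ for $x\in\ker\sigma$. So the row with entries $x_i^jv_l^j$ satisfies both conditions asymptotically, in a suitable orthonormal basis of $\C^k$. Let $V_n$ be the partial isometry in its polar decomposition.
\end{proof}

\section{Twisted embeddings of wreath products}\label{wreath}

\begin{definition}
A unitary in a unital $C^*$-algebra $E$ is \emph{special} if it lies in a finite-dimensional unital subalgebra and has determinant one in each simple summand of that subalgebra. Let $\cU_j(E)$ be the set of products of $j$ special unitaries.
\end{definition}

These sets are preserved by inversion and by unital $*$-homomorphisms. Every element of a finite perfect group of unitaries is special.

Degree gives a grading of $C^*(\Gamma_\Omega)$, whose part of degree zero is $C^*(\Lambda_\Omega)$. For $x\in C^*(\Gamma_\Omega)$, let $x^{(i)}$ be its copy in $C^*(\Gamma_{\Omega\times\{i\}})\subset C^*(\Gamma_{\Omega\times h})$. A homogeneous unitary $w\in C^*(\Gamma_\Omega)$ defines a $*$-homomorphism
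\[
\Phi_w\colon C^*(\Lambda_h)\to C^*(\Lambda_{\Omega\times h}),\qquad
(n,s)\mapsto\prod_{i}(w^{(i)})^{n(i)}\cdot(\mathrm{id}_\Omega\times s).
\]

For a $3$-cycle $\kappa$, let $p_\kappa:=1-\frac13(1+\kappa+\kappa^2)$. If $|\Omega|\ge3n$, let $I_n(\Omega)$ be the ideal of $C^*(\Gamma_\Omega)$ generated by $p_{\kappa_1}\cdots p_{\kappa_n}$, where the $\kappa_j$ are disjoint $3$-cycles. It does not depend on their choice. The ideal $I_1(\Omega)$ contains $1-s$ for every even permutation $s$, and hence all the differences $t_\omega-t_{\omega'}$. Also,
\begin{equation}\label{prod}
I_n(\Omega)I_{n'}(\Omega')\subset I_{n+n'}(\Omega\sqcup\Omega').
\end{equation}
If $|\Omega|>3n$, some $t_\omega$ commutes with the generator of $I_n(\Omega)$. Applying the expectation onto degree zero, we see that $I_n(\Omega)\cap C^*(\Lambda_\Omega)$ is then the ideal of $C^*(\Lambda_\Omega)$ with the same generator.

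Suppose $|\Omega|\ge4n$. By \eqref{prod}, a product of $n$ differences $t_\omega-t_{\omega'}$ over disjoint pairs vanishes in $C^*(\Gamma_\Omega)/I_n(\Omega)$. So, at each point of the joint spectrum of the $t_\omega$ in this quotient, all but at most $2n-2$ of them have a common value. This majority value is a continuous symmetric function on the joint spectrum. It defines a central unitary of degree one,
\[
\theta\in C^*(\Gamma_\Omega)/I_n(\Omega).
\]
The maps given by enlarging $\Omega$ or decreasing $n$ send $\theta$ to $\theta$.

\begin{lemma}\label{zeta}
Given $n\geq1$, for every sufficiently large $\Omega$ the unitary $\theta$ lifts to a unitary $\zeta\in C^*(\Gamma_\Omega)$ of degree one.
\end{lemma}
\begin{proof}
It suffices to find one such $\Omega$. For $n=1$, take $\zeta=t_\omega$.

Suppose $\zeta$ works for $n$. Enlarge $\Omega$ so that $|\Omega|$ is even and at least $4n+4$. Let $\Omega'=\Omega_1\sqcup\Omega_2\sqcup\Omega_3$ consist of three copies of $\Omega$, with corresponding copies $\zeta_j$ of $\zeta$. Let $\gamma$ be the even permutation exchanging $\Omega_1$ and $\Omega_2$, and put $r:=(1-\gamma)/2$. Then
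\[
w:=1-r+r\zeta_1\zeta_2\zeta_3^{-2}
\]
is a unitary in $C^*(\Lambda_{\Omega'})$.

We now work modulo $I_{n+1}(\Omega')$. Let $y_j:=\zeta_j\theta^*$ and $c:=y_1-1$. Each $y_j-1$ lies in the image of $I_n(\Omega_j)$, and $r\in I_1(\Omega_1\sqcup\Omega_2)$. By \eqref{prod}, $(y_1-1)(y_2-1)=0$ and $r(y_3-1)=0$. Hence $w=1+r(c+\gamma c\gamma)$ and $C^*(c)\gamma C^*(c)=0$.

It follows that $e_{ij}\otimes x\mapsto\gamma^ix\gamma^j$, for $i,j\in\{0,1\}$, defines a $*$-homomorphism on $M_2\otimes C^*(c)$. It sends $e_{00}\otimes c$ to $y_1-1$, and $\frac12(e_{00}-e_{01}-e_{10}+e_{11})\otimes c$ to $w-1$. A path of rank one projections in $M_2$ therefore joins $y_1$ to $w$ through unitaries in the image of $C^*(\Lambda_{\Omega'})$. Since $w$ lifts, $y_1$ lifts to a unitary $\tilde y\in C^*(\Lambda_{\Omega'})$. Then $\tilde y^*\zeta_1$ lifts $\theta$.
\end{proof}

\begin{lemma}\label{room}
Let $|\Omega|\ge5$, and let $y\in C^*(\Lambda_\Omega)$ be a unitary with $y-1\in I_1(\Omega)$. Let $d,N\in\mathbb N$. For every sufficiently large finite set $\Omega'$, there are non-zero matrix units $(e_{ij})_{i,j\in\Z/d\Z}$ in $C^*(\Alt(\Omega'))$ and a unitary $u\in C^*(\Lambda_{\Omega\sqcup\Omega'})$ such that, with $q:=1-\sum e_{ii}$:
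\begin{enumerate}
\item[(i)] $uq=q$ and $ue_{ii}u^*=e_{i+1,i+1}$;
\item[(ii)] $uy^*$ is within $1/N$ of an element of $\cU_5(C^*(\Lambda_{\Omega\sqcup\Omega'}))$;
\item[(iii)] if $\kappa$ is a $3$-cycle disjoint from $\Omega'$, then $N\tau(p_\kappa q)\le\tau(e_{00})$ for every tracial state $\tau$ on $C^*(\Alt(\Omega'\cup\supp\kappa))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n:=|\Omega'|\ge6$. In each simple summand of $C^*(\Alt(\Omega'))$, choose $d\times d$ matrix units of the largest possible even rank. Then $q$ has rank less than $2d$ in each summand.

Every non-trivial irreducible representation of $\Alt(n)$ has dimension at least $n-1$. There are at most $4^3$ double cosets of $\Alt(n)$ in $\Alt(n+3)$, as one sees from the action on ordered triples. So the $\Alt(n)$-fixed space of an irreducible representation of $\Alt(n+3)$ has dimension at most $8$. The normalized trace of a non-trivial irreducible representation of $\Alt(n+3)$ therefore satisfies
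\[
\tau(q)\le\frac{8+2d}{n-1},\qquad\tau(e_{00})=\frac{1-\tau(q)}d.
\]
In the trivial representation, $p_\kappa=0$. This proves (iii) for large $n$, with any prescribed constant in place of $N$.

Fix a $3$-cycle $\kappa$ in $\Omega$. Replace $y$ by $f(y)$, where $f\colon\T\to\T$ is continuous, within $1/N$ of the identity, and equal to $1$ near $1$. Functional calculus gives a positive contraction $b$, commuting with $y$, such that $b(y-1)=y-1$ and $b$ lies in the Pedersen ideal of $I_1(\Omega)\cap C^*(\Lambda_\Omega)$. Hence $b$ is a finite sum $\sum_jx_j^*p_\kappa x_j$, with $x_j\in C^*(\Lambda_\Omega)$.

For large $n$, the trace estimate gives partial isometries $v_j$ from $p_\kappa q$ onto orthogonal subprojections of $e_{00}$. Then $x:=\sum_jv_jx_j$ satisfies $x^*x=bq$ and $x=e_{00}xq$. Let $R_t:=\exp(t(x-x^*))$ and $R:=R_{\pi/2}$. The symmetry $J:=1-2e_{00}$ is special and anticommutes with $x-x^*$. Thus $R=(R_{\pi/4}JR_{\pi/4}^*)J\in\cU_2$.

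Let $c:=(y-1)q$. We have $(x-x^*)c=xc$ and $(x-x^*)xc=-c$, so $Rc=xc$. Likewise $Rc^*=xc^*$, and hence $RcR^*=xcx^*$. Write $y=y'y''$, where $y':=1+c$ and $y'':=q+y(1-q)$. The unitary $s:=q+\sum_ie_{i+1,i}$ is special. Define
\[
u:=(Ry'R^*)y''s.
\]
Both $Ry'R^*=1+xcx^*$ and $y''$ commute with each $e_{ii}$ and act as the identity on $q$. This gives (i). Finally, $uy^*=R\,(y'R^*y'^*)\,(ysy^*)\in\cU_5$, which gives (ii) for the original $y$.
\end{proof}

It will be important that the number $7$ below does not depend on the data.

\begin{theorem}\label{twist}
Let $h\ge2$, let $a\in D\otimes C^*(\Lambda_h)$ be self-adjoint, and let $\epsilon>0$. There are a finite set $\Omega$, a point $o\in\Omega$ and $v\in\cU_7(C^*(\Lambda_\Omega))$ such that
\[
\Delta_{C^*(\Lambda_{\Omega\times h})}(\Phi_{vt_o}(a))<\epsilon.
\]
\end{theorem}
\begin{proof}
Take $\Omega_1$, of even size, and $\zeta$ from Lemma \ref{zeta} for $n=h$. Fix $o\in\Omega_1$ and put $y_0:=\zeta^*t_o\in1+I_1(\Omega_1)$. Let $\Omega_2$ be a copy of $\Omega_1$, let $\gamma$ be the even permutation exchanging the two, and put $y:=\gamma y_0\gamma$. Then $\zeta yt_o^*=\zeta\gamma(y_0\gamma y_0^*)\zeta^*\in\cU_2$.

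Fix a prime $\ell\nmid h$. For each $k$, apply Lemma \ref{room} to $\Omega_2$ and $y$, with $d=\ell^k$ and $N=k$. We get $\Omega'_k$, $e_{ij}^k$, $q_k$ and $u_k$. Let $\Omega(k):=\Omega_1\sqcup\Omega_2\sqcup\Omega_k'$. Then $\|\zeta u_k-v_kt_o\|\le1/k$ for some $v_k\in\cU_7(C^*(\Lambda_{\Omega(k)}))$. So $(\Phi_{v_kt_o})_k$ and $(\Phi_{\zeta u_k})_k$ induce the same homomorphism
\[
\Phi\colon C^*(\Lambda_h)\to\cQ:=\prod_kC^*(\Lambda_{\Omega(k)\times h})\Big/\bigoplus_kC^*(\Lambda_{\Omega(k)\times h}).
\]
By Lemma \ref{seq}, it suffices to show that $\Delta_\cQ(\Phi(a))<\epsilon$.

\emph{Step 1: factorization of $\Phi$.} Let $B:=C^*(\Lambda_{\Omega_1\times h})\subset\cQ$ and $\alpha:=\Phi_\zeta$, which takes values in $B$. Fix a $3$-cycle $\kappa$ in $\Omega_1$, and let $I$ be the ideal of $B$ generated by $p:=\prod_ip_\kappa^{(i)}$. Every $\zeta^{(i)}$ equals $\theta$ modulo $I_h(\Omega_1\times h)$. Hence $\alpha(\Z_0^h)\subset1+I$.

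Let $Y$ be the group of $\ell$-adic integers and $E:=\C\oplus(C(Y)\rtimes\Z)$. Let $u\in E$ be the direct sum of $1$ and the canonical unitary. By Lemma \ref{room}(i), the assignments
\[
u\mapsto(u_k)_k,\qquad1_{j+\ell^mY}\mapsto\Big(\sum_{i\equiv j\bmod\ell^m}e_{ii}^k\Big)_{k\geq m}
\]
define a unital homomorphism from $E$ into the corresponding sequence algebra. Its $h$ copies in $\cQ$ commute, and they are permuted by $S_h$ acting on $(\Omega_2\sqcup\Omega_k')\times h$. All these elements commute with $B$. With $C:=E^{\otimes h}\rtimes S_h$, we obtain $\varphi\colon B\otimes C\to\cQ$ such that
\[
\Phi(g)=\varphi(\alpha(g)\otimes\psi(g)),\qquad\text{where }\psi(n,s):=\prod_i(u^{(i)})^{n(i)}s.
\]

The affine action of $\Gamma_j$ on $Y^j$ is minimal, uniquely ergodic and essentially free, for each $j\geq1$. So $C(Y^j)\rtimes\Gamma_j$ is simple and has a unique tracial state. It is the limit of the algebras $C((Y/\ell^mY)^j)\rtimes\Gamma_j\cong M_{\ell^{mj}}(C^*(\Gamma_j))$, and Lemma \ref{simple} applies. Since
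\[
C\cong\bigoplus_{j=0}^hM_{\binom hj}\otimes C^*(S_{h-j})\otimes(C(Y^j)\rtimes\Gamma_j),
\]
the algebra $C$ is $\AT$ of real rank zero.

\emph{Step 2: a simple subalgebra.} Let $Y_0:=\{x\in Y^h:\sum x_i=0\}$. The same reasoning shows that $\cS:=C(Y_0)\rtimes\Lambda_h$ satisfies the hypotheses of Lemma \ref{simple}. Here the stabilizers of $0$ in the finite quotients of $Y_0$ are $\ell^m\Z_0^h\rtimes S_h\cong\Lambda_h$.

The projection $e:=(0\oplus1)^{\otimes h}$ is central in $C$. Put $\bar e:=\varphi(e)\ne0$. The unitaries $\bar e\Phi(g)$ implement the affine action of $\Lambda_h$ on $\varphi(C(Y^h))$. Since $h$ is invertible in $Y$, we have the equivariant map
\[
Y^h\to Y_0,\qquad x\mapsto x-h^{-1}\Big(\sum x_i\Big)(1,\dots,1).
\]
It gives a unital embedding $\cS\subset\bar e\cQ\bar e$ whose restriction to $C^*(\Lambda_h)$ is $\bar e\Phi$.

\emph{Step 3: comparison.} We claim that $p':=\varphi(p\otimes(1-e))$ is subequivalent in $\cQ$ to every non-zero projection $f\in\cS$. For some $m$, we have $1_{\ell^mY_0}\precsim f$ in $\cS$, and $1_{\ell^mY_0}$ dominates $f':=\varphi(1_{(\ell^mY)^h})$.

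The projections $p'$ and $f'$ have natural representatives $p_k'$ and $f_k'$ in the finite-dimensional algebra $C^*(\Alt(\Omega_k'\cup\supp\kappa))^{\otimes h}$. An extreme trace $\tau$ on this algebra is a product $\bigotimes_i\tau_i$. By Lemma \ref{room}(iii),
\[
\tau(p_k')\le\sum_{\emptyset\ne J\subset h}\prod_{i\in J}\tau_i(p_\kappa q_k)\prod_{i\notin J}\tau_i(1-q_k)
\le\frac{2^h}k\prod_i\tau_i(1-q_k)=\frac{2^h\ell^{mh}}k\,\tau(f_k').
\]
So $p_k'\precsim f_k'$ for large $k$, which proves the claim.

\emph{Step 4: absorption.} Apply Lemma \ref{absorb} to $B$, $p$, $\alpha$, $(1-e)C$, $(1-e)\psi$ and $\epsilon/2$. We get $\sigma\colon C^*(\Lambda_h)\to M_r$. By Lemma \ref{excise}, there are a non-zero projection $f\in\cS$ and $V\in M_{1,r}(\cS)$, with $V^*V=1_r\otimes f$, such that $\bar e\Phi(a)$ is within $\epsilon/2$ of $V\sigma(a)V^*+a_1$, where
\[
a_1:=(\bar e-VV^*)\Phi(a)(\bar e-VV^*).
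\]
Take $w\in\cQ$ with $w^*w=p'$ and $ww^*\le f$. Then $\Phi(a)$ is within $\epsilon/2$ of $a_1+a_2+a_3$, where
\[
a_2:=V(\sigma(a)\otimes(f-ww^*))V^*,\qquad a_3:=(1-\bar e)\Phi(a)+V(\sigma(a)\otimes ww^*)V^*.
\]

These elements come from three mutually orthogonal subalgebras of $\cQ$. The first is a corner of $\cS$ and the second is finite-dimensional, so $\Delta$ vanishes on both. The third is the image of the algebra $R[r]$ of Lemma \ref{absorb} under $\varphi$, followed by conjugation by the partial isometry $\big(1-\bar e\ \ \ V(1_r\otimes w)\big)$. In it, $\Delta(a_3)<\epsilon/2$. Hence $\Delta_\cQ(\Phi(a))<\epsilon$.
\end{proof}

\section{A version of Berg's technique}\label{berg}

Let $G$ be an amenable group of permutations of $\Z$. Assume that $\sup_i|g(i)-i|<\infty$ for each $g\in G$, and that each $g\ne1$ moves infinitely many integers. With $\Z_+:=\{0,1,\dots\}$, consider the finitely supported functions
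\[
n_g:=1_{\Z_+}-1_{g(\Z_+)}.
\]

For a unital $C^*$-algebra $E$, let $\cW(E):=E^{\otimes\Z}\rtimes\Alt(\Z)$, where the tensor product is minimal and $\Alt(\Z)$ is the group of finitely supported even permutations. Let $\cW_M(E)$ be the subalgebra $E^{\otimes[-M,M]}\rtimes\Alt([-M,M])$. The group $G$ acts on $\cW(E)$ by permuting indices, and we write $g\cdot x$ for this action. For a unitary $v\in E$ and a finitely supported $n\colon\Z\to\Z$, let $v^n:=\prod_i(v^{(i)})^{n(i)}$.

For the shift on a UHF algebra, statements like the next one follow from the Rokhlin property \cite{BKRS}. We first spread $v$ over a long interval, as in Berg's technique. The remaining error is large only on a projection of small trace. We remove it by combining the usual homotopy argument for stable uniqueness (cf.\ \cite{DE}) with F{\o}lner averaging as in \cite{MS}.

\begin{theorem}\label{cocycle}
Given a finite set $F\subset G$ and $\epsilon>0$, there is $M$ with the following property. For every unital $E$, every $j$ and every $v\in\cU_j(E)$, there is a unitary $z\in\cW_M(E)$ such that
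\[
\|v^{n_g}(g\cdot z)-z\|\le j\epsilon\qquad\text{for }g\in F.
\]
\end{theorem}
\begin{proof}
Let $\beta_v$ be the automorphism of $\cW(E)$ which, on each $\cW_M(E)$, is conjugation by $v^{1_{[0,M]}}$. Then
\[
(vv')^{n_g}=\beta_v(v'^{\,n_g})v^{n_g},\qquad v^{n_g}(g\cdot\beta_v(x))=\beta_v(g\cdot x)v^{n_g}.
\]
So, if $z$ and $z'$ work for $v$ and $v'$, then $\beta_v(z')z$ works for $vv'$, and the errors add. We may therefore assume that $j=1$, that $E$ is finite-dimensional, and that $v=\exp(\ii y)$, where $y=y^*$ has trace zero in each simple summand and $\|y\|\le2\pi$.

Let $E_0\ni y$ be a maximal abelian subalgebra of $E$. Let $p$ be the unit of the sum of the non-commutative simple summands, so that $y=py$. Write $p=m_0+m_1$, where $m_0,m_1\in E_0$ are projections of normalized trace at least $1/3$ in each of these summands.

\emph{Step 1: choices.} Assume $1\in F=F^{-1}$, and let $r\ge1$ bound the displacements of the elements of $F$. Take an integer $n\geq2$ with $25r/n\le\epsilon$. Take a non-empty finite set $\Sigma\subset G$ with $|g\Sigma\setminus\Sigma|\le n^{-3}|\Sigma|$ for $g\in F$. Choose disjoint two-point sets $\{i_g,g(i_g)\}$, for $g\in\Sigma^{-1}\Sigma\setminus\{1\}$, and put
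\[
m:=\prod_gm_0^{(i_g)}m_1^{(g(i_g))}.
\]
The projections $f\cdot m$, for $f\in\Sigma$, are pairwise orthogonal. Let $L$ be the number of factors of $m$. Below, $N$ is an integer which is large in terms of $F$, $n$, $\Sigma$ and the $i_g$ only.

Let $\xi(i):=\min(1,\max(0,i/N))$. For $g\in G$ and $t\in[0,1]$, put
\[
y_g:=\sum_i\big(\xi(i)-\xi(g^{-1}(i))\big)y^{(i)},\qquad b_g^t:=\exp(\ii ty_g).
\]
Then $b_{gf}^t=b_g^t(g\cdot b_f^t)$. For $g\in F$, the sum has at most $2N$ non-zero coefficients, each of modulus at most $r/N$. Hence $\|y_g\|\le4\pi r$. The unitary $z_0:=\exp(\ii\sum_i(1_{\Z_+}-\xi)(i)y^{(i)})$ satisfies $v^{n_g}(g\cdot z_0)=z_0b_g^1$. So it suffices to find a unitary $z_1\in\cW_{3N}(E)$ with $\|b_g^1(g\cdot z_1)-z_1\|\le\epsilon$ for $g\in F$, and then to take $z:=z_0z_1$ and $M:=3N$.

In the commutative algebra $E_0^{\otimes\Z}$, let $\chi$ be the indicator function of the set where $\max_{g\in F}|y_g|>1/n$. Put
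\[
\chi_k:=\bigvee_{g\in F^k}g\cdot\chi\quad(k\geq0),\qquad\chi':=\bigvee_{f\in\Sigma}f^{-1}\cdot\chi_{n+1}.
\]
For large $N$, both $m$ and $\chi'$ belong to $\cW_{2N}(E)$.

\emph{Step 2: comparison.} We claim that $n\tau(\chi')\le\tau(m)$ for every extreme trace $\tau$ on $\cW_{2N}(E)$, if $N$ is large. The restriction of $\tau$ to $E^{\otimes[-2N,2N]}$ is the average, over $\Alt([-2N,2N])$, of a product $\bigotimes_i\tau_i$ of extreme traces. In each such product, the $y^{(i)}$ are independent and have mean zero. Chebyshev's inequality gives
\[
\tau(\chi')\le|\Sigma|\,|F|^{n+2}\,n^2\,\frac{8\pi^2r^2}N.
\]
Let $k$ be the number of indices $i$ with $\tau_i(p)=1$. If $2\pi rk/N\le1/n$, then $\tau(\chi')=0$, because $y=py$. Otherwise, $k>N/(2\pi rn)$. Since the alternating group is $L$-transitive, we then have
\[
\tau(m)\ge\Big(\frac{k-L}{3(4N+1)}\Big)^L,
\]
which is bounded away from zero as $N\to\infty$. This proves the claim, uniformly in $E$ and $v$.

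Hence there are partial isometries $w_1,\dots,w_{n-1}\in\cW_{2N}(E)$ from $\chi'$ onto orthogonal subprojections of $m(1-\chi')$.

\emph{Step 3: averaging.} Define a row $s=(s_0,\dots,s_{n-1})$ over $\cW_{3N}(E)$ by
\[
s_0:=\chi_{n+1},\qquad s_k:=|\Sigma|^{-1/2}\sum_{f\in\Sigma}(f\cdot w_k)(b_f^{k/n})^*\chi_{n+1}\quad(k\geq1).
\]
We have $f\cdot\chi'\ge\chi_{n+1}$ for $f\in\Sigma$. The ranges of the $f\cdot w_k$ are orthogonal to one another and to $\chi_{n+1}$. Thus $s^*s=1_n\otimes\chi_{n+1}$.

Fix $g\in F$, and let $b:=\diag(1,b_g^{1/n},\dots,b_g^{(n-1)/n})$. By the cocycle identity, for $k\geq1$,
\[
g\cdot s_k=|\Sigma|^{-1/2}\sum_{f\in g\Sigma}(f\cdot w_k)(b_f^{k/n})^*\,b_g^{k/n}\,(g\cdot\chi_{n+1}).
\]
The projection $g\cdot\chi_n$ lies below both $\chi_{n+1}$ and $g\cdot\chi_{n+1}$. The normalized sums over $g\Sigma\setminus\Sigma$ and over $\Sigma\setminus g\Sigma$ each have norm at most $n^{-3/2}$, by orthogonality. Therefore,
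\begin{equation}\label{equiv}
\|(g\cdot s-sb)(g\cdot\chi_n)\|\le2/n.
\end{equation}

\emph{Step 4: the homotopy argument.} Let $e:=\frac1n\sum_{k=0}^{n-1}\chi_k$. Then $\chi\le e\le\chi_n$ and $\|g\cdot e-e\|\le1/n$. Take a self-adjoint $K\in M_n$, with $\|K\|\le\pi$, such that $\exp(\ii K)$ is the forward cyclic shift. Let $U:=\exp(\ii K\otimes e)$. Let $b'$ be obtained from $b$ by replacing its first entry with $b_g^1$.

On $\chi$, we have $UbU^*=\diag(b_g^{(n-1)/n},1,b_g^{1/n},\dots,b_g^{(n-2)/n})$, which is within $4\pi r/n$ of $b'$. On $1-\chi$, both $b$ and $b'$ are within $1/n$ of $1$. Since $\|g\cdot U-U\|\le\pi/n$, we get
\begin{equation}\label{shift}
\|b'(g\cdot U)b^*-U\|\le(\pi+4\pi r)/n.
\end{equation}

The formula $\Psi(V):=1+s(V-1)s^*$ defines a $1$-Lipschitz homomorphism from the unitary group of $M_n(E_0^{\otimes\Z})$ to that of $\cW(E)$. Let $z_1:=\Psi(U)$. Since $g\cdot U-1$ is supported on $g\cdot\chi_n$, \eqref{equiv} shows that $g\cdot z_1$ is within $8/n$ of $\Psi(b(g\cdot U)b^*)$. Also, $b_g^1$ is within $1/n$ of $1+\chi_{n+1}(b_g^1-1)=\Psi(b'b^*)$. Together with \eqref{shift}, this gives
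\[
\|b_g^1(g\cdot z_1)-z_1\|\le(9+\pi+4\pi r)/n\le\epsilon.\qedhere
\]
\end{proof}

\section{The $C^*$-algebra of a topological full group}\label{main}

Fix $x_0\in X$. The formula $g(T^ix_0)=T^{g(i)}x_0$ realizes $[[T]]$ as a group of permutations of $\Z$. By minimality and \cite{JM}, it satisfies the assumptions of Section \ref{berg}. The \emph{index map} \cite{GPS} is the homomorphism $\ind\colon[[T]]\to\Z$ given by $\ind(g):=\sum_in_g(i)$.

For a clopen set $Z\subset X$, let $T_Z\in[[T]]$ be the first return map to $Z$, extended by the identity. Let $G_Z$ be the group of elements of $[[T]]$ supported in $Z$.

\begin{lemma}\label{shrink}
Let $U\subset Z$ be non-empty clopen sets. Some finite perfect subgroup of $G_Z$ contains an element $v_0$ such that $v_0T_Z\in G_U$.
\end{lemma}
\begin{proof}
Take a non-empty clopen $V\subset U$ such that $V,T_UV,\dots,T_U^4V$ are disjoint. Partition $Z$ into Kakutani--Rokhlin towers for $T_Z$ over $V$, with each level contained in $U$ or disjoint from $U$. Each tower has at least five levels in $U$, and $T_V^{-1}T_Z$ permutes its levels cyclically.

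Let $\kappa\in G_U$ transpose two levels in each tower of even height. Then $v:=\kappa T_V^{-1}T_Z$ lies in the product of the alternating groups of the towers. The element $v_0:=T_Zv^{-1}T_Z^{-1}$ satisfies $v_0T_Z=T_V\kappa\in G_U$.
\end{proof}

\begin{theorem}\label{thm}
Let $(X,T)$ be a Cantor minimal system, and let $H$ be a group with $[[T]]'\le H\le\ker(\ind)$. Then $C^*(H)$ is an $\AT$-algebra of real rank zero.
\end{theorem}
\begin{proof}
Since $H$ is countable, it suffices to show that $\Delta_{C^*(H)}(b)=0$ whenever
\[
b=\sum_{g\in F}\big(d_g\otimes g+(d_g\otimes g)^*\big),
\]
where $F\subset H$ is finite, $d_g\in D$ and $\sum\|d_g\|\le1$. Fix $\epsilon>0$. Take $r\ge1$ such that each element of $F$ is locally of the form $T^i$ with $|i|\le r$. Take $M\ge r$ from Theorem \ref{cocycle}.

Choose a clopen neighbourhood $Z$ of $x_0$ such that the sets $T^iZ$, for $|i|\le M+r$, are disjoint, and each $g\in F$ agrees with $T^{g(i)-i}$ on each of these sets $T^iZ$. Let $E:=C^*(G_Z\cap[[T]]')$, which is nuclear. There is a homomorphism $\cW_{M+r}(E)\to C^*([[T]]')$ which sends $x^{(i)}$ to $T^ixT^{-i}$, and sends even permutations to the corresponding permutations of the sets $T^iZ$. On $\cW_M(E)$, it turns the action of $g\in F$ into conjugation by $g$. So, for every $v\in\cU_8(E)$, there is a unitary $z\in C^*([[T]]')$ with
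\begin{equation}\label{inner}
\|v^{n_g}g-zgz^*\|\le8\epsilon\qquad\text{for }g\in F.
\end{equation}
Here and below, $v^{n_g}$ means $\prod_i(T^ivT^{-i})^{n_g(i)}$.

Next, we decompose $g$ into a rotation and a permutation, as in \cite{GM}. Cut every orbit just before each visit to $Z$, and call the resulting finite segments \emph{columns}. For $g\in F$, put
\[
\bar g:=(T_Z^{n_g})^{-1}g.
\]
The element $g$ moves a point to the next column exactly when its image lies in some $T^iZ$ with $n_g(i)=1$. It moves it to the previous column exactly when its image lies in some $T^iZ$ with $n_g(i)=-1$. In both cases, $(T_Z^{n_g})^{-1}$ moves it back to its own column. So $\bar g$ preserves each column.

Hence there is a clopen partition $Z=\bigsqcup_jZ_j$, with constant return time $h_j>2r$ on $Z_j$, such that all the $\bar g$ lie in the finite group $P=\prod_jS_{h_j}$ of permutations of the levels of the towers over the $Z_j$. Since $\ind(g)=0$, we have $T_Z^{n_g}\in[[T]]'$. Thus $\bar g\in P\cap H$.

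Put $h:=h_1$, and let $s_g\in S_h$ be the first component of $\bar g$. Reading the support of $n_g$ modulo $h$, we get $\lambda_g:=(n_g,s_g)\in\Lambda_h$. Apply Theorem \ref{twist}, with $D\otimes C^*(P\cap H)$ in place of $D$, to
\[
a:=\sum_{g\in F}\big(d_g\otimes\bar g\otimes\lambda_g+(d_g\otimes\bar g\otimes\lambda_g)^*\big).
\]
We get $\Omega$, $o$ and $v_1\in\cU_7(C^*(\Lambda_\Omega))$ such that $\Delta(\Phi_{v_1t_o}(a))<\epsilon$.

By minimality, there is a non-empty clopen set of the form $U=U'\sqcup T^lU'$ which has disjoint translates $T^{k_\omega}U\subset Z_1$, indexed by $\omega\in\Omega$, with $k_o=0$. Take $v_0$ from Lemma \ref{shrink}, and put $t:=v_0T_Z\in G_U$. Define $\iota\colon\Gamma_{\Omega\times h}\to[[T]]$ by
\[
\iota(t_{(\omega,i)}):=T^{k_\omega+i}\,t\,T^{-k_\omega-i},
\]
with $S_{\Omega\times h}$ permuting the disjoint sets $T^{k_\omega+i}U$ by powers of $T$. By the form of $U$, a transposition is sent to a product of two conjugate involutions. Hence $\iota(\Lambda_{\Omega\times h})\subset[[T]]'$.

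For $s\in P\cap H$, let $\iota'(s)$ be the identity on $\bigsqcup_{\omega,i}T^{k_\omega+i}U$ and agree with $s$ elsewhere. It differs from $s$ by an element of $\iota(S_{\Omega\times h})$, so it belongs to $H$. The homomorphisms $\iota'$ and $\iota$ have commuting ranges, and they induce
\[
\varphi\colon C^*(P\cap H)\otimes C^*(\Lambda_{\Omega\times h})\to C^*(H).
\]

Let $v:=\iota(v_1^{(0)})v_0\in\cU_8(E)$, and let $w:=vT_Z=\iota((v_1t_o)^{(0)})\in C^*(G_{Z_1})$. We compute the $i$-th factor of $v^{n_g}T_Z^{n_g}$. If $n_g(i)=1$, then $i\ge0$ and the factor is $T^iwT^{-i}$. If $n_g(i)=-1$, then $i<0$ and, since $T_Z=T^h$ on $Z_1$, the factor is
\[
T^iv^*T_Z^{-1}T^{-i}=T^iT_Zw^*T_Z^{-1}T^{-i}=T^{h+i}w^*T^{-h-i}.
\]
Consequently,
\[
v^{n_g}g=v^{n_g}T_Z^{n_g}\bar g=\varphi\big(\bar g\otimes\Phi_{v_1t_o}(\lambda_g)\big).
\]

By \eqref{inner}, $zbz^*$ is within $16\epsilon$ of $\varphi(\Phi_{v_1t_o}(a))$. The tensor product of $C^*(P\cap H)$ with a circle algebra is a circle algebra. Hence $\Delta_{C^*(H)}(b)=\Delta_{C^*(H)}(zbz^*)<17\epsilon$.
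\end{proof}

\begin{corollary}\label{cons}
Let $H$ be as in Theorem \ref{thm}.
\begin{enumerate}
\item[(i)] For every unitary representation $\rho$ of $H$, the algebra $C^*_\rho(H)$ is $\AT$, with real rank zero and stable rank one.
\item[(ii)] The decomposition rank and the nuclear dimension of $C^*(H)$ equal one.
\item[(iii)] $K_*(C^*(H))$ is torsion-free. As $T$ and $H$ vary, the graded group $K_0\oplus K_1$, with its graded dimension range, is a complete isomorphism invariant for the algebras $C^*(H)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Every $\AT$-algebra has stable rank one, torsion-free $K$-theory and decomposition rank at most one \cite{Ri,KW}. Item (i) follows by passing to quotients. By \cite[Theorem 3.5 and Corollary 3.8]{Sc}, the quotient $C^*_\pi(H)=C^*_\pi([[T]])$ has $K_1$-group $\Z$. So $C^*(H)$ is not AF, and its nuclear dimension is not zero. The last assertion is Elliott's classification of $\AT$-algebras of real rank zero \cite{El}.
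\end{proof}

\begin{corollary}\label{sharp}
For $[[T]]'\le H\le[[T]]$, the following are equivalent:
\begin{enumerate}
\item[(i)] the index map vanishes on $H$;
\item[(ii)] $C^*(H)$ is an $\AT$-algebra;
\item[(iii)] $C^*(H)$ has stable rank one;
\item[(iv)] $C^*(H)$ has real rank zero.
\end{enumerate}
If they fail, as they do for $H=[[T]]$, then $C^*(H)$ has stable rank two.
\end{corollary}
\begin{proof}
We have seen that (i) implies the other conditions and that (ii) implies (iii). Suppose $\ind(H)=d\Z$ with $d\neq0$. Then $C(\T)$ is a quotient of $C^*(H)$, so (iv) fails.

Let $B:=C^*_\pi([[T]])=C^*_\pi([[T]]')$, and let $z$ be the canonical generator of $C(\T)$. The map $g\mapsto z^{\ind(g)/d}\otimes\pi(g)$ induces a surjection $C^*(H)\to C(\T,B)$, because its range contains $1\otimes B$. So $C([0,1],B)$ is a quotient of $C^*(H)$. Take a unitary $u\in M_n(B)$ with non-zero class in $K_1(B)$. The line segment from $1$ to $u$ is not a limit of invertible elements of $C([0,1],M_n(B))$. Hence (iii) fails.

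Finally, $C^*(H)\cong C^*(H\cap\ker(\ind))\rtimes\Z$, and a crossed product by $\Z$ raises stable rank by at most one \cite[Theorem 7.1]{Ri}.
\end{proof}

\section{Odometers and subshifts}\label{examples}

\begin{example}
If $T$ is an odometer, then $[[T]]$ is an increasing union of groups $\Gamma_{n_k}$ \cite[Proposition 2.1]{Ma2}. So $C^*([[T]]')$ is given as a limit of subhomogeneous algebras of unbounded dimension, and Theorem \ref{thm} reduces the dimension to one. In particular, \cite[Question 4.2]{Sc} has a positive answer. The group $[[T]]'$ is elementary amenable and not locally finite. This is consistent with the obstructions to real rank zero in \cite[Theorem 2.3]{Sc} and \cite{Mo}, since the group is simple, is not finitely generated, and has infinite Hirsch length.
\end{example}

\begin{example}
If $T$ is a minimal subshift, then $[[T]]'$ is infinite, simple and finitely generated \cite{Ma1}. By Corollary \ref{cons}, its $C^*$-algebra has decomposition rank one, although the group is not virtually nilpotent; compare \cite[Section 7]{EGM}.
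\end{example}

We have not computed the invariant in Corollary \ref{cons}(iii). Our argument also relies on semiprojectivity of circle algebras, and it gives no bound on the decomposition rank when the index map is non-zero.

\begin{question}
What is the decomposition rank of $C^*([[T]])$?
\end{question}

\end{document}
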